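\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\RPA}{\mathrm{RPA}}

\title{Analysis of the Coupled-Cluster Doubles Method\\ for the Electron Gas in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The coupled-cluster doubles (CCD) method is analyzed for a metal, the three-dimensional electron gas with the bare Coulomb interaction. In this system the orbital gap closes and perturbation theory diverges as the number of electrons grows. We prove that, above a fixed density, the full CCD equations have a solution for every closed-shell electron number, in the complete plane-wave basis as well as in truncated ones. The solution is unique in an explicit class, and it is the limit of an iteration whose rate does not depend on the size of the system. The CCD energy per electron has a thermodynamic limit, and this limit obeys the Gell-Mann--Brueckner law, with both the logarithmic and the constant term. In the mean-field regime, where the ground-state energy is known rigorously, the CCD error is smaller than the correlation energy by a power of the electron number. The proof combines an exact factorization of the ring terms with a gap that the nonlinear equations are shown to generate by themselves.
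\end{abstract}

\noindent\textbf{Key words.} coupled-cluster method; electron gas; thermodynamic limit; size extensivity; existence and uniqueness; Gell-Mann--Brueckner formula

\smallskip
\noindent\textbf{AMS subject classifications.} 65Z05, 81V70, 81V55, 47H10

\section{Introduction}

The coupled-cluster (CC) method originated in nuclear physics \cite{CK}, became the reference method of quantum chemistry after the work of \v{C}\'{i}\v{z}ek \cite{Cizek}, and is by now applied to solids as well. Its use for large systems rests on two expectations. The exponential ansatz should keep the energy proportional to the number $N$ of electrons, and the nonlinear amplitude equations should remain meaningful where perturbation theory is not.

The classical test of both expectations is the homogeneous electron gas. Its orbital gap closes as $N\to\infty$, and its second-order energy per electron diverges. By summing ring diagrams, Macke \cite{Macke} and Gell-Mann and Brueckner \cite{GB} arrived at a correlation energy per electron of
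\begin{equation}\label{GMB}
\frac{1-\log 2}{\pi^2}\,\log r_s-0.0469\ldots+o(1)\quad\text{hartree},\qquad r_s\to0,
\end{equation}
where $r_s$ is the Wigner--Seitz radius; see \cite{LG} for the value of the constant. Freeman \cite{Freeman} and Bishop and L\"uhrmann \cite{BL1} found these diagrams in the CC doubles (CCD) equations, see also \cite{SHSor}, and the ring part was solved in closed form in \cite{BL1}. Since then it has been widely held that CCD is well defined for metals and reproduces \eqref{GMB}.

The full equations, however, also contain ladder, crossed-ring and exchange terms, which have infrared singularities of their own. For the full equations the evidence has been approximate \cite{BL2} or numerical \cite{SG,SHS}, and it shows that the matter is delicate. Shepherd, Henderson and Scuseria \cite{SHS} observed apparently divergent energies when only the ladders, or only the antisymmetrized rings, are kept. They also observed that the so-called mosaic terms open a gap in the effective orbital energies and seem to restore convergence. The perturbative triples correction diverges again \cite{SG,Masios}.

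The mathematical theory of the CC method was founded by Schneider and Rohwedder \cite{Schneider,RS} on local strong monotonicity. Laestadius and Kvaal \cite{LK} carried it over to Arponen's extended method and the bivariational principle, and expressed the hope that existence and uniqueness could be proved in much wider settings. Later work treats other coordinates \cite{KLB}, uses degree theory \cite{CL}, and replaces monotonicity by inf-sup conditions \cite{HMW,HM}. In these works $N$ is fixed, and the error estimates depend on a spectral gap and on the norm of the cluster operator. Results that are uniform in the system size exist for weakly coupled gapped spin systems \cite{Yarotsky,BDL} and for the finite-size error in insulators \cite{XL}. We know of no theorem which shows that the CCD equations of a metal can be solved as $N\to\infty$.

Here we prove such a theorem for the Coulomb electron gas, with no term of the CCD equations omitted. The only condition on the physical parameters is that $r_s$ lie below a threshold, which depends neither on $N$ nor on the basis. This is not a regime of convergent perturbation theory, since the ring terms become arbitrarily large at small momentum transfer. We solve these terms exactly, in the presence of all the others. Their solution forces the mosaic terms to open a gap of order $r_s^{3/2}$ times the Fermi energy, and this gap is large enough to control the remaining terms. We then prove that the CCD energy per electron converges as $N\to\infty$ and that the limit satisfies \eqref{GMB}.

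Two ideas are taken from earlier work. The factorization of the ring equation goes back to Bishop and L\"uhrmann \cite{BL1}, and the equation itself is a discrete form of Chandrasekhar's $H$-equation \cite{Chandra}. The role of the mosaic terms was discovered numerically in \cite{SHS}. For the comparison with the Schr\"odinger equation we quote Christiansen, Hainzl and Nam \cite{CHN1,CHN2}, who determined the correlation energy of the Coulomb gas in the mean-field regime. Regular potentials had been treated in \cite{BNPSS}, and a recent upper bound for dense Fermi gases in the thermodynamic limit is given in \cite{BLPS}. Our statements about the thermodynamic limit concern the CCD energy; we do not prove \eqref{GMB} for the exact ground state.

Section~\ref{sec:ansatz} sets up the CCD equations and solves their ring part. In Section~\ref{sec:analysis} we rewrite them as a fixed-point problem. Theorem~\ref{thm:inv} shows that the gap reproduces itself, and Theorem~\ref{thm:contr} that the map is a contraction. The main results follow. Theorem~\ref{thm:main} gives existence and uniqueness for all $N$, and Theorem~\ref{thm:energy} determines the energy with an error bound that is uniform per electron. Corollary~\ref{cor:mf} bounds the error relative to the exact ground-state energy in the mean-field regime. Finally, Theorem~\ref{thm:tl} establishes the thermodynamic limit and the law \eqref{GMB}.

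\section{The exponential ansatz for the electron gas}\label{sec:ansatz}

\subsection{The CCD equations in a periodic box}

We measure momenta in units of the Fermi momentum $k_F$ and energies in units of the Fermi energy. For an integer $M\ge1$, let
\[
h=(M+\tfrac12)^{-1/2},\qquad \Gamma=h\mathbb Z^3,\qquad \int_p:=h^3\sum_{p\in\Gamma}.
\]
Thus $\Gamma$ is the momentum lattice of a cubic box of side $2\pi/h$. The occupied and the virtual momenta are
\[
B=\{p\in\Gamma:|p|<1\},\qquad U=\{p\in\Gamma:1<|p|\le K\},\qquad 4\le K\le\infty,
\]
where $K=\infty$ is the complete basis. There are $\nu\in\{1,2\}$ spin states and $N=\nu|B|$ electrons. Every closed shell with $|B|>1$ arises in this way, and $h^3|B|$ lies between two absolute positive constants. By the choice of $h$,
\[
\xi_p:=\big||p|^2-1\big|\ge h^2/2\qquad(p\in\Gamma).
\]
The Hamiltonian is
\begin{equation}\label{H}
H=\sum_{p,\alpha}|p|^2\,\hat a^\dagger_{p\alpha}\hat a_{p\alpha}
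+\frac{h^3}{2}\sum_{q,p,p',\alpha,\alpha'}v(q)\,
\hat a^\dagger_{p+q,\alpha}\hat a^\dagger_{p'-q,\alpha'}\hat a_{p'\alpha'}\hat a_{p\alpha},
\qquad v(q)=\frac{g}{|q|^2},
\end{equation}
with $v(0)=0$. Another value of $v(0)$ would only add a constant to $H$. In atomic units $g=1/(\pi^2k_F)$, and our unit of energy is $1/(2\pi^4g^2)$ hartree. The thermodynamic limit is $h\to0$ at fixed $g$, and in this limit
\begin{equation}\label{rs}
g=\pi^{-2}\,(2\nu/9\pi)^{1/3}\,r_s .
\end{equation}

The reference $\phi_0$ is the determinant that fills $B$. The letters $i,j,k,l$ denote elements of $B$, and $a,b,c,d$ denote elements of $U$. An \emph{amplitude} is a real function $t_{ij}^{ab}$ on the quadruples with $i+j=a+b$, extended by zero to all other arguments, such that
\[
t_{ij}^{ab}=t_{ji}^{ba}=t_{-i,-j}^{-a,-b}.
\]
It defines the cluster operator $T=\frac{h^3}{2}\sum t_{ij}^{ab}E_{ai}E_{bj}$, where $E_{ai}=\sum_\alpha\hat a^\dagger_{a\alpha}\hat a_{i\alpha}$. The CCD equations require that $e^{-T}He^T\phi_0$ be orthogonal to all doubly excited determinants. The singles equations then hold as well, by conservation of momentum, so that CCD and CCSD coincide.

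To write out the equations, we introduce
\begin{align}
u_{ai}&=1+\int_k\big(\nu\,t_{ik}^{ac}-t_{ik}^{ca}\big),\qquad c=i+k-a,\label{u}\\
\sigma_i&=\int_{a\in U}v(a-i)(1-u_{ai}),\qquad \sigma_a=\int_{i\in B}v(a-i)(1-u_{ai}),\label{sigma}\\
\omega_{ai}&=\omega^0_{ai}+X_i-X_a+\sigma_a+\sigma_i,\label{omega}
\end{align}
where
\[
\omega^0_{ai}=|a|^2-|i|^2=\xi_a+\xi_i,\qquad X_p=\int_{k\in B}v(p-k).
\]
We write $u(t)$ and $\sigma(t)$ when the dependence on $t$ matters. The function $\sigma$ collects the mosaic terms, and $\omega_{ai}$ is the difference of two Brueckner orbital energies. The CCD equations read
\begin{equation}\label{CCD}
\Omega_{ij}^{ab}(t):=(\omega_{ai}+\omega_{bj})\,t_{ij}^{ab}+v(a-i)\,u_{ai}u_{bj}+R_{ij}^{ab}(t)=0,
\end{equation}
where
\begin{equation}\label{R}
\begin{split}
R_{ij}^{ab}(t)={}&\int_c v(c-a)\,t_{ij}^{cd}+\int_k v(k-i)\big(t_{kl}^{ab}-t_{kj}^{ac}-t_{kj}^{cb}\big)
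-\int_k v(k-j)\big(t_{ik}^{cb}+t_{ik}^{ac}\big)\\
&+\int_k\int_c v(k-c)\,t_{kl}^{ab}t_{ij}^{cd}\\
&+\int_k\int_d v(k-d)\big(t_{kj}^{ac}t_{il}^{db}+t_{ik}^{ca}t_{lj}^{db}+t_{ik}^{ac}t_{lj}^{bd}-\nu\,t_{ik}^{ac}t_{lj}^{db}\big).
\end{split}
\end{equation}
Each amplitude in \eqref{R} has one index that is neither external nor summed. That index is fixed by conservation of momentum in the amplitude. The correlation energy is
\begin{equation}\label{Ec}
E_c(t):=\langle\phi_0,(e^{-T}He^T-H)\phi_0\rangle=\frac{\nu h^3}{2}\sum_{a,i}v(a-i)(u_{ai}-1)=-\frac\nu2\sum_{i\in B}\sigma_i .
\end{equation}

\begin{remark}
Equations \eqref{CCD}--\eqref{Ec} are the standard ones, with the terms regrouped. The spin-orbital amplitudes of $T$ are $h^3(t_{ij}^{ab}\delta\delta-t_{ij}^{ba}\delta\delta)$, where each $\delta$ joins the spin of an upper index to the spin of the index below it. Inserting them into the spin-orbital CCD equations \cite{SB} gives the residual $h^3(\Omega_{ij}^{ab}\delta\delta-\Omega_{ij}^{ba}\delta\delta)$, each closed loop contributing a factor $\nu$. For $\nu=2$, \eqref{CCD} is the usual closed-shell system, see for example \cite{KM}. For $\nu=1$, every solution of \eqref{CCD} solves the spin-orbital equations.
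\end{remark}

\subsection{The ring equation}

If $R$ and the last term in \eqref{u} are dropped and $\omega$ is held fixed, \eqref{CCD} reduces to a closed equation for $u$ at each momentum transfer $q=a-i$. We need this equation with a general right-hand side. The next lemma is a discrete version of the classical factorization \cite{Chandra,BL1}.

\begin{lemma}[Ring equation]\label{lem:ring}
Let $A>0$, and let $f_n,\omega_n>0$ for $n$ in a finite set. The system
\begin{equation}\label{ring}
u_n\Big(1+A\sum_{n'}\frac{u_{n'}}{\omega_n+\omega_{n'}}\Big)=f_n
\end{equation}
has exactly one positive solution. Put
\[
G(z)=1+A\sum_n\frac{u_n}{z+\omega_n},\qquad Q(s)=2A\sum_n\frac{f_n\omega_n}{\omega_n^2+s^2}.
\]
Then $u_n=f_n/G(\omega_n)$, and for $z>0$
\begin{equation}\label{WH}
\log G(z)=\frac1\pi\int_0^\infty\frac{z\log(1+Q(s))}{z^2+s^2}\,ds,\qquad
A\sum_nu_n=\frac1\pi\int_0^\infty\log(1+Q(s))\,ds .
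\end{equation}
\end{lemma}

\begin{proof}
With $u_n=e^{w_n}$, the positive solutions are the critical points of
\[
\sum_n(e^{w_n}-f_nw_n)+\frac A2\sum_{n,n'}\frac{e^{w_n+w_{n'}}}{\omega_n+\omega_{n'}}.
\]
This function is strictly convex and tends to infinity with $|w|$, so it has exactly one critical point.

The rational functions $G(z)G(-z)$ and $1+2A\sum_nf_n\omega_n/(\omega_n^2-z^2)$ are even and tend to $1$ at infinity. Their poles are simple, and by \eqref{ring} their residues agree. Hence they are equal. Since $G$ has positive residues, it has one zero to the left of each pole. Thus $G(z)=\prod(z+\zeta)/(z+\omega)$, where the product runs over the distinct values $\omega$ of $\omega_n$ and $\zeta>\omega$. It follows that $1+Q(s)=\prod(\zeta^2+s^2)/(\omega^2+s^2)$. The first formula in \eqref{WH} now follows from
\begin{equation}\label{logint}
\frac1\pi\int_0^\infty\frac{z\log(\zeta^2+s^2)}{z^2+s^2}\,ds=\log(z+\zeta).
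\end{equation}
Multiplying it by $z$ and letting $z\to\infty$ gives the second.
\end{proof}

\section{Analysis of CCD from screening}\label{sec:analysis}

\subsection{The screened iteration $\cS$}

We set
\[
\ell=\log(1/g),\qquad e_p=\xi_p+g^{3/2},\qquad \Delta=h^2/2+g^{3/2},
\]
so that $e_p\ge\Delta$. With $|q|_h=\max(|q|,h)$, let
\[
\bar v(q)=\frac{g}{|q|_h^2},\qquad W(q)=\min\Big\{\bar v(q),\,1+\frac{\Delta}{|q|_h}\Big\}.
\]
The weight $W$ plays the part of a screened interaction. Amplitudes are measured in the norm
\[
\|t\|=\sup\frac{(e_a+e_b+e_i+e_j)\,|t_{ij}^{ab}|}{W(a-i)} .
\]
If $\|t\|<\infty$, then $t_{ij}^{ab}=O(|a|^{-4})$. Hence all sums in \eqref{u}--\eqref{Ec} converge absolutely and $T\phi_0$ has finite kinetic energy, also when $K=\infty$.

\begin{definition}
Let $c_0\in(0,1/8]$ be the absolute constant that will be fixed in Theorem~\ref{thm:inv}. The set $\cA$ consists of all pairs $(t,\sigma)$, with $t$ an amplitude and $\sigma$ an even real function on $B\cup U$, such that
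\begin{equation}\label{A}
\|t\|\le g^{-1/16},\qquad |\sigma_p|\le\ell g^{3/2},\qquad \tfrac12\xi_p+\sigma_p\ge c_0e_p .
\end{equation}
An amplitude $t$ is \emph{admissible} if $u(t)>0$ and $(t,\sigma(t))\in\cA$.
\end{definition}

For small $g$ the set $\cA$ contains $(0,g^{3/2})$. It is convex, and it is complete for the norm
\begin{equation}\label{norm}
\|(t,\sigma)\|=\|t\|+g^{-25/16}\|\sigma\|_\infty .
\end{equation}

We define a map $\cS$ on $\cA$, in which $t$ and $\sigma$ are independent variables. Given $(t,\sigma)$, let $\omega$ be as in \eqref{omega}, let $r=R(t)$, and put
\begin{equation}\label{y}
y=y^R+y^X,\qquad y^R_{ai}=-\nu\int_k\frac{r_{ik}^{ac}}{\omega_{ai}+\omega_{ck}},\qquad y^X_{ai}=-\int_kt_{ik}^{ca}.
\end{equation}
For $q\ne0$, let $L_q=\{i\in B:i+q\in U\}$, and identify $i\in L_q$ with the pair $(a,i)=(i+q,i)$. We apply Lemma~\ref{lem:ring} on $L_q$ with
\[
A=\nu h^3v(q),\qquad f=1+y,
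\]
and the energies $\omega_{ai}$. This gives functions $Q_q$, $G_q$ and a solution $\hat u_{ai}=(1+y_{ai})/G_q(\omega_{ai})$. Finally, $\cS(t,\sigma)=(\hat t,\hat\sigma)$, where
\begin{equation}\label{S}
\hat t_{ij}^{ab}=-\frac{v(a-i)\,\hat u_{ai}\hat u_{bj}+r_{ij}^{ab}}{\omega_{ai}+\omega_{bj}}
\end{equation}
and $\hat\sigma$ is given by \eqref{sigma} with $\hat u$ in place of $u$. The function $r$ has the symmetries of an amplitude, and $\omega$, $y$, $\hat u$ are invariant under $(a,i)\mapsto(-a,-i)$. Hence $\hat t$ is an amplitude and $\hat\sigma$ is even. We shall see in Theorem~\ref{thm:inv} that $\omega>0$ and $1+y>0$ on $\cA$ for small $g$, so that $\cS$ is defined.

\begin{lemma}\label{lem:fix}
Suppose that $\cS$ is defined on $\cA$. Its fixed points are exactly the pairs $(t,\sigma(t))$ in which $t$ is an admissible solution of \eqref{CCD}.
\end{lemma}

\begin{proof}
Suppose that $(\omega_{ai}+\omega_{bj})t_{ij}^{ab}+v(a-i)w_{ai}w_{bj}+r_{ij}^{ab}=0$ for a function $w$ with $w_{-a,-i}=w_{ai}$. We insert this in the first term of the sum in \eqref{u} and replace $k$ by $-k$. With $q=a-i$ we obtain
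\begin{equation}\label{ident}
u_{ai}(t)=1+y_{ai}-\nu v(q)\,w_{ai}\int_{k\in L_q}\frac{w_{k+q,k}}{\omega_{ai}+\omega_{k+q,k}} .
\end{equation}
At a fixed point we may take $w=\hat u$. By \eqref{ring}, the right-hand side is then $\hat u_{ai}$. So $u(t)=\hat u>0$ and $\sigma=\sigma(t)$, and \eqref{S} becomes \eqref{CCD}.

Conversely, for an admissible solution and $\sigma=\sigma(t)$ we may take $w=u(t)$. Then \eqref{ident} says that $u(t)$ is a positive solution of \eqref{ring}. Hence $\hat u=u(t)$, and $(t,\sigma)$ is a fixed point.
\end{proof}

\subsection{Notation and preparation}

From now on $0<g\le g_0$, where $g_0$ is an absolute constant that is decreased finitely many times. Constants $C$ do not depend on $g$, $h$ or $K$. We write
\[
x\lesssim x'\qquad\text{if}\qquad x\le C\ell^{C}x' .
\]
Any positive power of $g$ therefore absorbs the factors hidden in $\lesssim$. We shall often use
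\begin{equation}\label{hDelta}
h\le g^{-3/4}\Delta,\qquad h^2\le2\Delta .
\end{equation}
The first of these inequalities lets us treat all box sizes together, without any arithmetic information on lattice points near spheres.

To each lattice point we attach the cube of side $h$ centered at it. Comparing with these cubes shows that $\int_{q\ne0}\varphi(|q|)\le8\int_{\mathbb R^3}\varphi(|x|)\,dx$ for nonincreasing $\varphi\ge0$.

\begin{lemma}\label{lem:count}
Let $x\in\Gamma$, $0\ne q\in\Gamma$ and $0<s\le100$.
\begin{itemize}
\item[(a)] $\displaystyle\int_{\xi_p\le s}1\le C(s+h)$ and $\displaystyle\int_{\xi_p\le s}\bar v(p-x)\le Cg(s+h)\log\Big(2+\frac1{s+h}\Big)$.
\item[(b)] $\displaystyle\int_{i\in L_q,\ \omega^0\le s}1\le C(s+h)\Big(\frac{s}{|q|}+h\Big)$.
\item[(c)] If $|q|\ge3$, then $\omega^0\ge|q|^2/3$ on $L_q$. If $|q|\le3$, then $\omega^0\le5|q|$ on $L_q$, and
\[
C^{-1}|q|\le\int_{L_q}1\le C|q|,\qquad \int_{L_q}\omega^0=h^3|B|\,|q|^2 .
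\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The cubes of the points with $\xi_p\le s$ lie in the shell $\{x':||x'|-1|\le s+h\}$, which gives the first bound. A sphere meets a ball of radius $\varrho$ in an area of at most $C\varrho^2$. So for $\varrho\ge h$, the points that also satisfy $|p-x|\le\varrho$ have measure at most $C\varrho^2\min(\varrho,s+h)$. We sum over dyadic $\varrho$ between $h$ and $2$, and use the first bound for $|p-x|>1$.

(b) We have $\xi_i\le\omega^0=2i\cdot q+|q|^2$. The cubes in question thus lie in the same shell, and also in a slab of width $s/(2|q|)+2h$. A sphere of radius $\varrho$ meets a slab of width $w$ in an area of at most $2\pi\varrho w$.

(c) The pointwise bounds follow from $|i|<1$. Let $|q|\le3$. Then $L_q$ does not depend on $K$, since $K\ge4$. The upper bound on its measure follows from (a) and $h\le|q|$. For the lower bound, let $n=\lceil2/|q|\rceil\le5/|q|$. For every $i\in B$, one of the points $i,i+q,\dots,i+(n-1)q$ lies in $L_q$. Hence $|B|\le n|L_q|$. Finally, the sum of $2i\cdot q+|q|^2$ over $B$ equals $|B||q|^2$, and the terms with $i+q\in B$ cancel under $i\mapsto-i-q$.
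\end{proof}

\begin{lemma}\label{lem:sums}
For all $x,p\in\Gamma$ and $q\ne0$,
\begin{gather}
\kappa:=\sup_{x}\int_p\frac{\bar v(p-x)}{e_p}\lesssim g^{1/4},\label{kappa}\\
\int_p\frac{v(p-x)}{e_p^{1/2}(1+|p|)^{2}}\lesssim g,\qquad
\int_{k\in B}\frac{v(k-x)}{e_k^{1/2}}\lesssim\frac{g}{(1+|x|)^2},\label{half}\\
\chi(q):=\int_{i\in L_q}\frac1{e_i+e_{i+q}}\le C\ell\min\Big\{\frac{|q|}{\Delta},1,\frac1{|q|^2}\Big\},\label{chi}\\
|X_p-2\pi g|\lesssim g^{1/4}e_p .\label{X}
\end{gather}
\end{lemma}

\begin{proof}
The region $|p|\ge2$ contributes at most $Cg$ to \eqref{kappa} and to the first sum in \eqref{half}. We divide the rest into $O(\ell)$ shells $s/2<e_p\le s$, with dyadic $s\ge\Delta$. By Lemma~\ref{lem:count}(a), each shell contributes at most $Cg\ell(s+h)/s$ to \eqref{kappa} and $Cg\ell(s+h)/\sqrt s$ to \eqref{half}. Now apply \eqref{hDelta}. For the decay in $x$, note that $v(k-x)\le4g/|x|^2$ if $|x|\ge2$, and that $\int_Be_k^{-1/2}\le C$ by the same decomposition.

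For $|q|\le\Delta$ and for $|q|\ge3$, \eqref{chi} follows from Lemma~\ref{lem:count}(c). Otherwise we decompose according to $s/2<e_i+e_{i+q}\le s$, where $\Delta\le s\le C|q|$. By Lemma~\ref{lem:count}(b), each of the $O(\ell)$ pieces contributes at most
\begin{equation}\label{piece}
C\Big(\frac{s}{|q|}+\frac{h}{|q|}+h+\frac{h^2}{s}\Big),
\end{equation}
which is bounded.

Since $0\le X_p\le Cg$, it suffices to prove \eqref{X} for $\xi_p\le1/2$. We compare $X_p$ with
\[
g\int_{|x|<1}\frac{dx}{|p-x|^2}=2\pi g+\pi g\,\frac{1-|p|^2}{|p|}\log\frac{1+|p|}{|1-|p||}=2\pi g+O\big(g\xi_p\log(2/\xi_p)\big).
\]
The cubes within distance $2h$ of $p$ cause an error $O(gh)$. The other cubes that meet the unit sphere cause an error $O(gh\log(2/h))$, by Lemma~\ref{lem:count}(a). So do the remaining cubes, because $|\nabla|x|^{-2}|=2|x|^{-3}$. Finally, $x\log(2/x)\le C\ell(x+g^{3/2})$ for $0<x\le1$. We use this for $x=\xi_p$ and $x=h$, together with \eqref{hDelta}.
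\end{proof}

For a function $\varphi$ of pairs $(a,i)$, let
\[
[\varphi]=\max\Big\{\sup_i\int_{a\in U}v(a-i)|\varphi_{ai}|,\ \sup_a\int_{i\in B}v(a-i)|\varphi_{ai}|\Big\}.
\]
This measures the effect of $\varphi$ on the mosaic terms. Put $\rho(q)=\min\{1,g|q|^{-2},g|q|^{-4}\}$. From \eqref{chi} and by direct integration,
\begin{equation}\label{rho}
W\chi+\min(1,v\chi)\lesssim\rho,\qquad[\rho]\le\int_qv\rho\le Cg^{3/2},\qquad\int_qv\rho\min(|q|,1)\lesssim g^2 .
\end{equation}

The next lemma shows that all terms of $R$ are small. Its first step is a variant of the $3G$ inequality of potential theory.

\begin{lemma}\label{lem:R}
Write $R(t)=R_1(t)+R_2(t,t)$, with $R_1$ linear and $R_2$ bilinear as in \eqref{R}. Then, with $q=a-i$,
\[
|R_1(t)_{ij}^{ab}|\lesssim g^{1/4}\|t\|\,W(q),\qquad|R_2(t,t')_{ij}^{ab}|\lesssim g^{1/4}\|t\|\,\|t'\|\,W(q).
\]
Moreover,
\begin{equation}\label{yX}
\sup\Big|\int_kt_{ik}^{ca}\Big|\lesssim g^{1/4}\|t\|,\qquad\Big[\int_kt_{ik}^{ca}\Big]\lesssim g^2\|t\| .
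\end{equation}
\end{lemma}

\begin{proof}
As a function of $|q|_h$, $W$ is nonincreasing and $|q|_h^2W$ is nondecreasing. If $|p-x'|_h\ge|x-x'|_h/2$, then $W(p-x')\le4W(x-x')$. Otherwise $|x-p|_h\ge|x-x'|_h/2$, and
\[
\bar v(x-p)W(p-x')\le4\bar v(x-x')W(p-x')\le4W(x-x')\bar v(p-x').
\]
Therefore
\begin{equation}\label{3G}
\int_p\frac{\bar v(x-p)W(p-x')}{e_p}\le8\kappa\,W(x-x')\qquad(x,x'\in\Gamma).
\end{equation}

Let $\|t\|=\|t'\|=1$. In the order of \eqref{R}, the six amplitudes in $R_1$ are bounded by
\[
\frac{W(c-i)}{e_c},\quad\frac{W(a-k)}{e_k},\quad\frac{W(a-k)}{e_k},\quad\frac{W(q)}{e_k},\quad\frac{W(b-k)}{e_k},\quad\frac{W(q)}{e_k}.
\]
By \eqref{3G} or \eqref{kappa}, and since $b-j=-q$, each term is at most $8\kappa W(q)$.

The first two integrands in $R_2$ are bounded by $W(a-k)\bar v(k-p)W(p-i)/(e_ke_p)$, with $p=c$ and $p=d$, respectively. Two applications of \eqref{3G}, with $W\le\bar v$, give $64\kappa^2W(q)$. The next two integrands are bounded by
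\[
W(q)\,\frac{\bar v(a-k)\bar v(k-d)}{e_ke_d}\qquad\text{and}\qquad W(q)\,\frac{\bar v(k-d)\bar v(d-j)}{e_ke_d},
\]
and each gives $\kappa^2W(q)$. The last integrand vanishes unless $k\in L_{-q}$, and it is bounded by $\nu W(q)^2\bar v(k-d)/((e_k+e_{k-q})e_d)$. It gives $\nu\kappa\chi(q)W(q)^2\lesssim\kappa W(q)$, by \eqref{rho}.

Finally, $|t_{ik}^{ca}|\le v(k-a)\,e_k^{-1/2}(e_a+e_i)^{-1/2}$. The second bound in \eqref{half} yields
\begin{equation}\label{yXpt}
\Big|\int_kt_{ik}^{ca}\Big|\lesssim\frac{g}{(e_a+e_i)^{1/2}(1+|a|)^2}.
\end{equation}
Now \eqref{yX} follows from $e_p\ge g^{3/2}$ and another use of \eqref{half}.
\end{proof}

\subsection{Proof of contractivity}

We first show that the gap assumed in \eqref{A} is reproduced by the ring terms.

\begin{theorem}\label{thm:inv}
There are absolute constants $c_0\in(0,1/8]$ and $g_0>0$ such that, for $0<g\le g_0$, the map $\cS$ is defined on $\cA$ and $\cS(\cA)\subset\cA$. Moreover, $\|\hat t\|\lesssim1$ on $\cA$.
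\end{theorem}

\begin{proof}
We leave $c_0$ open for the moment. The constants $C$ and $g_0$ may depend on it, but the constants $c_1,c_2,c_3>0$ below do not. Let $(t,\sigma)\in\cA$.

\emph{Denominators and sources.} By \eqref{omega}, \eqref{A} and \eqref{X},
\begin{equation}\label{den}
\omega_{ai}\ge\tfrac12\omega^0_{ai}+\tfrac12c_0(e_a+e_i),\qquad|\omega_{ai}-\omega_{ai}^0|\lesssim g^{1/4}\omega_{ai}^0+g^{3/2}.
\end{equation}
In the same way, for $|q|\le3$ we have on $L_q$
\[
\omega\le2\omega^0+3\ell g^{3/2}\le m:=10|q|+3\ell g^{3/2}\lesssim|q|+\Delta .
\]
Lemma~\ref{lem:R} gives $|r|\lesssim g^{1/8}W$. Hence $|y^R|\lesssim g^{1/8}W\chi\lesssim g^{1/8}\rho$. With \eqref{rho} and \eqref{yX} we get
\begin{equation}\label{ybd}
\sup|y|\lesssim g^{1/8},\qquad[y]\lesssim g^{3/2+1/8}.
\end{equation}
In particular $1/2\le f\le2$, and $\cS$ is defined.

\emph{Screening.} Since $G_q\ge1$ and $\hat u\le2$, we have for $z>0$
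\begin{equation}\label{Gup}
0\le1-G_q(z)^{-1}\le\min\{1,G_q(z)-1\}\le C\min(1,v\chi).
\end{equation}
For $|q|\le3$ let $P=2A\sum_{L_q}f\omega$. Lemma~\ref{lem:count}(c) and \eqref{den} give
\begin{equation}\label{P}
P\ge c_1g,\qquad P\ge C^{-1}v(q)\,|q|\,(|q|+\Delta).
\end{equation}
The first bound uses only $\omega\ge\omega^0/2$ and $f\ge1/2$. As $\omega\le m$,
\begin{equation}\label{Qlow}
1+Q_q(s)\ge1+\frac{P}{m^2+s^2}.
\end{equation}
By \eqref{WH} and \eqref{logint}, it follows that
\begin{equation}\label{Glow}
G_q(z)^{-1}\le\frac{z+m}{z+\sqrt{m^2+P}}\le\frac{2m}{m+\sqrt{m^2+P}}\qquad(0<z\le m).
\end{equation}
Put $\theta(q)=\min(1,m^2/P)$ for $|q|\le3$, and $\theta(q)=1$ otherwise. By \eqref{P}, and since $W=v$ for $|q|>3$,
\begin{equation}\label{theta}
v(q)\theta(q)\lesssim W(q).
\end{equation}
Thus $v(q)\hat u_{ai}\hat u_{bj}\le Cv(q)\theta(q)\lesssim W(q)$. With \eqref{S} and \eqref{den} this proves $\|\hat t\|\lesssim1$. In particular $\|\hat t\|\le g^{-1/16}$.

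\emph{The gap.} We write $1-\hat u=(1-G^{-1})-yG^{-1}$, and correspondingly $\hat\sigma=\sigma'+\sigma''$. By \eqref{ybd}, $|\sigma''|\lesssim g^{3/2+1/8}$. By \eqref{Gup} and \eqref{chi},
\[
0\le\sigma'_p\le C\int_qv(q)\min(1,g\ell|q|^{-2})\le C\ell^{1/2}g^{3/2}.
\]
Hence $|\hat\sigma_p|\le\ell g^{3/2}$. If $\xi_p\ge g^{3/2}$, then $\frac12\xi_p+\hat\sigma_p\ge\frac14\xi_p\ge\frac18e_p$, as required.

Now let $\xi_p<g^{3/2}$. This forces $h\le\sqrt2\,g^{3/4}$, so the lattice is fine on the scale $\sqrt g$. Consider the $q\in\Gamma$ with
\[
\sqrt g\le|q|\le2\sqrt g,\qquad\pm\,q\cdot p\ge|q|/2,
\]
where the sign is $+$ for $p\in B$ and $-$ for $p\in U$. Their measure is at least an absolute constant times $g^{3/2}$. For each of them, $p$ and $p+q$ lie on opposite sides of the unit sphere, $v(q)\ge1/4$, and $m\le21\sqrt g$. By \eqref{Glow} and $P\ge c_1g$, we have $1-G^{-1}\ge c_2$ on the corresponding pair. All other contributions to $\sigma'_p$ are nonnegative, so $\sigma'_p\ge c_3g^{3/2}$. Therefore $\hat\sigma_p\ge\frac12c_3g^{3/2}\ge\frac14c_3e_p$. We take $c_0=\min(c_3/4,1/8)$.
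\end{proof}

The denominators near the Fermi surface depend strongly on $\sigma$, so $\hat t$ is not insensitive to $\sigma$. The point of the next proof is that $\hat\sigma$ is. This is the reason for the weight in \eqref{norm}.

\begin{theorem}\label{thm:contr}
For $g\le g_0$, the derivative of $\cS$ at each point of $\cA$ has norm at most $1/2$, and $\cS$ is a contraction on $\cA$ with constant $1/2$.
\end{theorem}

\begin{proof}
A dot denotes the derivative in a direction $(\dot t,\dot\sigma)$. Termwise differentiation is justified by \eqref{WH} and the bounds below. Put $\tau=\|\dot t\|$ and $\varsigma=g^{-3/2}\|\dot\sigma\|_\infty$. Then
\[
|\dot\omega|\le2g^{3/2}\varsigma,\qquad|\dot\omega|/\omega\le C\varsigma,\qquad|\dot r|\lesssim g^{3/16}\tau\,W,
\]
the last by Lemma~\ref{lem:R}. The argument for \eqref{ybd} gives
\begin{equation}\label{ydot}
\sup|\dot y|\lesssim g^{1/8}(\tau+\varsigma),\qquad[\dot y]\lesssim g^{3/2+1/8}(\tau+\varsigma).
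\end{equation}

The number $\log G_q(z)$, at $z=\omega_{ai}$, varies through $z$, through the weights $f$ in $Q_q$, and through the energies $\omega$ in $Q_q$. We treat these in turn.

From the definition of $G$ we have $|\partial_z\log G|\le1/z$. The first contribution is thus at most $2g^{3/2}\varsigma/z$.

The variation of $f$ changes $Q$ by at most $2Q\sup|\dot y|$. Also $Q/(1+Q)\le\min(1,Q(0))\le C\min(1,v\chi)$. By \eqref{WH} and \eqref{rho}, the second contribution is $\lesssim\rho(q)\sup|\dot y|$.

Since $|\partial_\omega(\omega/(\omega^2+s^2))|\le1/(\omega^2+s^2)$, the third contribution is at most $2g^{3/2}\varsigma\,I$, where
\[
I=\frac1\pi\int_0^\infty\frac{z}{z^2+s^2}\,\frac{2A}{1+Q_q(s)}\sum_{L_q}\frac{f}{\omega^2+s^2}\,ds .
\]
We use the identity
\[
\frac1\pi\int_0^\infty\frac{z\,ds}{(z^2+s^2)(\omega^2+s^2)}=\frac1{2\omega(\omega+z)}.
\]
With $1+Q\ge1$, it gives $I\le z^{-1}A\sum f/\omega$. For $|q|\le3$ we may instead use \eqref{Qlow} and $(m^2+s^2)/(\omega^2+s^2)\le1+m^2/(\omega^2+s^2)$. As $\omega,z\le m$, this gives
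\[
I\le\frac AP\sum_{L_q}f\Big(1+\frac{m^2}{\omega z}\Big)\le\frac{2m^2}{P}\,\frac Az\sum_{L_q}\frac f\omega .
\]
By \eqref{theta} and \eqref{rho}, we conclude that $I\le C\theta v\chi/z\lesssim1/z$ for all $q$.

Adding the three contributions, we obtain
\begin{equation}\label{udot}
\frac{|\dot{\hat u}_{ai}|}{\hat u_{ai}}\lesssim|\dot y_{ai}|+\rho(a-i)\sup|\dot y|+\frac{g^{3/2}\varsigma}{e_a+e_i}.
\end{equation}
The last term is at most $\varsigma$. Differentiating \eqref{S} and using $v\hat u\hat u+|r|\lesssim W$, we find
\[
\|\dot{\hat t}\|\lesssim g^{1/8}\tau+\varsigma .
\]
On the other hand, $[(e_a+e_i)^{-1}]\le\kappa$. So \eqref{udot}, \eqref{ydot}, \eqref{rho} and \eqref{kappa} give
\[
\|\dot{\hat\sigma}\|_\infty\le[\dot{\hat u}]\lesssim g^{3/2+1/8}(\tau+\varsigma).
\]
In the norm \eqref{norm}, the direction has length $\tau+g^{-1/16}\varsigma$. Its image has length
\[
\lesssim g^{1/8}\tau+\varsigma+g^{1/16}(\tau+\varsigma)\lesssim g^{1/16}\big(\tau+g^{-1/16}\varsigma\big).
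\]
Since $\cA$ is convex, the same bound holds for differences, by the mean value theorem applied to each component. It remains to decrease $g_0$.
\end{proof}

\subsection{Existence, uniqueness and energy estimates}

\begin{theorem}\label{thm:main}
There are absolute constants $g_0,c_0,C>0$ such that the following holds for all $0<g\le g_0$, all $M\ge1$, all $K\in[4,\infty]$ and $\nu\in\{1,2\}$.
\begin{itemize}
\item[(i)] The CCD equations \eqref{CCD} have exactly one admissible solution $t_*$, and $\|t_*\|\le C\ell^C$. The iterates of $\cS$ converge to $(t_*,\sigma(t_*))$ from any point of $\cA$, and each step at least halves the error.
\item[(ii)] The Brueckner gap of this solution satisfies
\[
c_0\,g^{3/2}\le\min_{a,i}\omega_{ai}\le10h+3\ell g^{3/2}.
\]
\item[(iii)] If $K<\infty$, the Jacobian $D\Omega(t_*)$ is invertible on the space of amplitudes. Consequently there is exactly one amplitude $\lambda_*$ such that $(t_*,\lambda_*)$ is a critical point of the Lagrangian $E_c(t)+\sum\lambda_{ij}^{ab}\,\Omega_{ij}^{ab}(t)$.
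\end{itemize}
\end{theorem}

\begin{proof}
Part (i) follows from Theorems~\ref{thm:inv} and~\ref{thm:contr}, Banach's fixed-point theorem and Lemma~\ref{lem:fix}. The lower bound in (ii) is contained in \eqref{den}. The upper bound is $\omega\le m$ for $|q|=h$.

For (iii), suppose that $D\Omega(t_*)\dot t=0$, and let $t=t_*+\varepsilon\dot t$, $\sigma=\sigma(t)$. Then $\Omega(t)=O(\varepsilon^2)$, so \eqref{ident} holds for $w=u(t)>0$ up to $O(\varepsilon^2)$. By \eqref{WH}, the positive solution of \eqref{ring} depends smoothly on $f$. Hence $\hat u=u(t)+O(\varepsilon^2)$ and $\cS(t,\sigma)=(t,\sigma)+O(\varepsilon^2)$. Thus $(\dot t,D\sigma(t_*)\dot t)$ is fixed by the derivative of $\cS$, and it vanishes by Theorem~\ref{thm:contr}. The equation for $\lambda_*$ is linear, and its matrix is the transpose of $D\Omega(t_*)$.
\end{proof}

\begin{remark}
(i) The Hartree--Fock gap tends to zero with $h$, whereas the lower bound in Theorem~\ref{thm:main}(ii) does not depend on $h$. This proves, at high density, the behavior observed in \cite{SHS}. The gap belongs to the truncated equations and does not indicate that the gas is an insulator.

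(ii) For $\nu=2$, the Lagrangian above is the usual one, up to a linear change of the multipliers. It is the bivariational functional of \cite{LK}, linearized in the left amplitudes and restricted to doubles.
\end{remark}

We turn to the energy. Let $F(x)=\log(1+x)-x$. The ring energy of Gell-Mann and Brueckner, in the given box and basis, is $E_\RPA=\sum_{q\ne0}\Psi_q^0$, where
\[
\Psi^0_q=\frac1{2\pi}\int_0^\infty F(Q^0_q(s))\,ds,\qquad Q^0_q(s)=2\nu v(q)\int_{L_q}\frac{\omega^0}{(\omega^0)^2+s^2}.
\]
Their second-order exchange energy is
\[
E_x=\frac{\nu}{2h^3}\int_i\int_j\int_a\frac{v(a-i)\,v(a-j)}{D^0},\qquad D^0=\omega^0_{ai}+\omega^0_{bj}=2(a-i)\cdot(a-j),
\]
where the sum is restricted to $b=i+j-a\in U$. From $|F(x)|\le\min(x,x^2/2)$ and Lemma~\ref{lem:count}(c),
\begin{equation}\label{Psibd}
|\Psi^0_q|\le Cg|q|^{-1}\quad(|q|\le3),\qquad|\Psi^0_q|\le Cg^2|q|^{-6}\quad(|q|\ge3).
\end{equation}

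\begin{theorem}\label{thm:energy}
In the setting of Theorem~\ref{thm:main},
\[
|E_c(t_*)-E_\RPA-E_x|\le CNg^{13/6}
\]
with an absolute constant $C$.
\end{theorem}

\begin{proof}
All quantities are evaluated at the fixed point. Since $\|t_*\|\lesssim1$, Lemma~\ref{lem:R} and \eqref{Gup} now give
\begin{equation}\label{fp}
|r|\lesssim g^{1/4}W,\qquad|y^R|\lesssim g^{1/4}\rho,\qquad|y|\lesssim g^{1/4},\qquad|u-1|\lesssim g^{1/4}+\rho .
\end{equation}
In \eqref{Ec} we write $u-1=(u-f)+y$. The second formula in \eqref{WH}, together with $\int_0^\infty Q_q\,ds=\pi A\sum f$, gives the exact expression
\begin{equation}\label{exactE}
h^3E_c=\int_q\Psi_q+\frac\nu2\int_i\int_av(a-i)\big(y^R_{ai}+y^X_{ai}\big),\qquad\Psi_q=\frac1{2\pi}\int_0^\infty F(Q_q(s))\,ds .
\end{equation}
As $h^3N$ is bounded below, it suffices to compare \eqref{exactE} with $h^3(E_\RPA+E_x)$ up to an error $\lesssim g^{11/5}$. By \eqref{fp}, \eqref{rho} and $\int_{L_q}1\le C\min(|q|,1)$, the term with $y^R$ is $\lesssim g^{9/4}$.

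\emph{The ring term.} The first bound in \eqref{Psibd} holds for $\Psi_q$ as well. Hence the momenta $|q|\le g^{3/4}$ contribute $O(g^{5/2})$ to both $\int\Psi_q$ and $\int\Psi^0_q$. For $|q|>g^{3/4}$ we claim that
\[
\chi^0(q):=\int_{L_q}\frac1{\omega^0}\lesssim\min(1,|q|^{-2}).
\]
This is clear for $|q|\ge3$. For $|q|\le3$ we sum \eqref{piece} over dyadic $s$ between $h^2$ and $10|q|$, which gives $\chi^0\le C+C(h/|q|)\log(2/h)$. If $h\ge g$, this is at most $C\ell$, since $h\le|q|$. If $h<g$, it is bounded, since $|q|>g^{3/4}$.

We now interpolate linearly between the data $(1,\omega^0)$ and $(1+y,\omega)$ in $Q$. Along the way the energies are at least $\omega^0/2$, so $|F'(Q)|\le\min(1,Q(0))\lesssim\rho(q)$. The derivative of $Q$ has an $s$-integral of at most $CA\sum(|y|+|\omega-\omega^0|/\omega^0)$. By \eqref{fp} and \eqref{den},
\[
|\Psi_q-\Psi^0_q|\lesssim\rho(q)v(q)\big(g^{1/4}\min(|q|,1)+g^{3/2}\chi^0(q)\big).
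\]
By \eqref{rho}, the sum $\int_q$ of the right-hand side is $\lesssim g^{9/4}$.

\emph{The exchange term.} We first show that
\begin{equation}\label{J}
J_\gamma:=\int_i\int_j\int_a\frac{v(a-i)\,v(a-j)}{(D^0)^\gamma}\le Cg^2\qquad(1\le\gamma\le7/5).
\end{equation}
For $|a|>2$ the integrand is at most $Cg^2|a|^{-6}$. For $|a|\le2$ we use $(D^0)^\gamma\ge(\xi_a\xi_i\xi_j)^{\gamma/3}$. By Lemma~\ref{lem:count}(a), with dyadic $s$ between $h^2/2$ and $2$,
\[
\int_{i\in B}\frac{v(a-i)}{\xi_i^{\gamma/3}}\le Cg\sum_s\frac{s+h}{s^{\gamma/3}}\log\Big(2+\frac1{s+h}\Big)\le Cg,
\]
because $\gamma/3\le7/15<1/2$. The sum over $j$ is the same, and likewise $\int_{|a|\le2}\xi_a^{-\gamma/3}\le C$. This proves \eqref{J}.

By \eqref{CCD}, we have $-t_{ij}^{ba}=(v(a-j)u_{bi}u_{aj}+r_{ij}^{ba})/D$, where $D=\omega_{bi}+\omega_{aj}$. Note that $D^0=\omega^0_{bi}+\omega^0_{aj}$. From \eqref{fp} and \eqref{den},
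\[
\Big|t_{ij}^{ba}+\frac{v(a-j)}{D^0}\Big|\lesssim\frac{v(a-j)}{D^0}\Big(g^{1/4}+\rho(a-j)+\frac{g^{3/2}}{D^0+g^{3/2}}\Big).
\]
If $|a-j|\ge1$, then $\rho(a-j)\le g$. Otherwise $|a-i|\le3$, so that $D^0\le6|a-j|$ and
\[
\rho(a-j)\le(g|a-j|^{-2})^{1/5}\le Cg^{1/5}(D^0)^{-2/5}.
\]
The last term in the bracket is at most $(g^{3/2}/D^0)^{2/5}$. So the bracket is at most $Cg^{1/5}(1+(D^0)^{-2/5})$. The term with $y^X$ in \eqref{exactE} therefore differs from $h^3E_x$ by $\lesssim g^{1/5}(J_1+J_{7/5})\lesssim g^{11/5}$.
\end{proof}

Because Theorem~\ref{thm:energy} is uniform in $h$, it applies also when $g$ and $h$ tend to zero together. This allows a comparison with the Schr\"odinger equation. Consider spinless fermions on the torus $[0,2\pi]^3$, with
\[
H_N=-\sum_{n=1}^N\Delta_{x_n}+k_F^{-1}\sum_{n<n'}V(x_n-x_{n'}),\qquad V(x)=(2\pi)^{-3}\sum_{0\ne k\in\mathbb Z^3}\frac{V_0}{|k|^2}\,e^{ik\cdot x}.
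\]
Here $V_0>0$ is fixed and $N=\#\{p\in\mathbb Z^3:|p|\le k_F\}$. With $M=\lfloor k_F^2\rfloor$, the operator $h^2H_N$ is the Hamiltonian \eqref{H} for $\nu=1$ and $g=V_0(2\pi)^{-3}h/k_F$. In our notation, with $K=\infty$, Christiansen, Hainzl and Nam \cite[Corollary 1.3]{CHN2} prove that for every $\varepsilon>0$
\begin{equation}\label{CHN}
\inf\operatorname{spec}H_N=\langle\phi_0,H_N\phi_0\rangle+h^{-2}(E_\RPA+E_x)+O(k_F^{5/6+\varepsilon})\qquad(k_F\to\infty).
\end{equation}
The upper bound in \eqref{CHN} is from \cite{CHN1}. The correlation energy $h^{-2}(E_\RPA+E_x)$ is of order $k_F\log k_F$.

\begin{corollary}\label{cor:mf}
For every $V_0>0$ and all sufficiently large $k_F$, the CCD equations of $H_N$ in the complete basis have a solution whose total energy satisfies, for every $\varepsilon>0$,
\[
E_{\mathrm{CCD}}-\inf\operatorname{spec}H_N=O(k_F^{5/6+\varepsilon}).
\]
Thus CCD recovers the exact correlation energy up to a relative error $O(N^{-1/18+\varepsilon})$.
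\end{corollary}

\begin{proof}
Since $g=O(k_F^{-2})$, Theorems~\ref{thm:main} and~\ref{thm:energy} apply for large $k_F$. The error in Theorem~\ref{thm:energy}, multiplied by $h^{-2}$, is $O(k_F^{5-13/3})=O(k_F^{2/3})$. Now use \eqref{CHN}.
\end{proof}

\subsection{The thermodynamic limit}

\begin{theorem}\label{thm:tl}
Let $0<g<g_0$, and let $r_s$ be given by \eqref{rs}. Along every sequence of systems with $h\to0$, with $K\to\infty$ or $K=\infty$, and with coupling constants tending to $g$, the energy $E_c(t_*)/N$ converges. The limit depends only on $g$ and $\nu$. In hartree it equals
\[
e_{\mathrm{CCD}}(r_s)=\frac{\nu(1-\log2)}{2\pi^2}\,\log r_s+C^{\mathrm{GB}}_\nu+O(r_s^{1/6})\qquad(r_s\to0).
\]
Here $C^{\mathrm{GB}}_\nu$ is the Gell-Mann--Brueckner constant, that is, the constant term in the expansion of the ring and second-order exchange integrals. In particular, $e_{\mathrm{CCD}}$ satisfies \eqref{GMB} for $\nu=2$.
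\end{theorem}

\begin{proof}
\emph{Existence of the limit.} In this part constants may depend on $g$. We call a sequence of lattice functions of hole and particle momenta \emph{convergent} if its values converge whenever the hole momenta tend to points of $\{|p|<1\}$ and the particle momenta tend to points of $\{|p|>1\}$. We claim that $\cS$ maps convergent sequences $(t,\sigma)\in\cA$ to convergent sequences.

Fix convergent external momenta, and write each lattice sum as the Lebesgue integral of a function that is constant on cubes. For almost all values of the integration variables, no internal momentum tends to the unit sphere. The integrands in $X_p$, \eqref{R} and $y^X$ therefore converge almost everywhere.

These integrands are also uniformly integrable. Indeed, each amplitude in them has a particle--hole pair that contains an external momentum, as the proof of Lemma~\ref{lem:R} shows. Its momentum transfer thus stays away from zero. Since $e_p\ge g^{3/2}$, the amplitude is bounded, and it is $O(|p|^{-4})$ in a summed particle momentum $p$. The only singular factor is a single $v$, which is locally bounded in $L^{5/4}$. By Vitali's theorem, $X$, $\omega$, $r$ and $y^X$ are convergent.

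Since $\omega\ge c_0g^{3/2}$, dominated convergence now applies successively to $y^R$, to $Q_q(s)$ for $q$ tending to a nonzero limit, and to the integral \eqref{WH} for $G_q$. Hence $\hat u$ and $\hat t$ are convergent. By \eqref{Gup}, the bound on $y^R$, and \eqref{yXpt}, we have $|1-\hat u_{ai}|\le C(1+|a|)^{-2}$. So $\hat\sigma$ is convergent too, and the claim is proved.

Let $(t^{(n)},\sigma^{(n)})=\cS^n(0,g^{3/2})$. For each $n$, the sequence $\sigma^{(n)}$ is bounded and convergent, so its average over $B$ has a limit. By Theorem~\ref{thm:main}, $\|\sigma^{(n)}-\sigma(t_*)\|_\infty\le C2^{-n}$ uniformly along the sequence of systems. By \eqref{Ec},
\[
\frac{E_c(t_*)}{N}=-\frac1{2|B|}\sum_{i\in B}\sigma_i(t_*),
\]
and so this quantity converges. Merging two sequences shows that the limit is the same for all of them.

\emph{Limits of the ring and exchange energies.} We have $h^3N\to4\pi\nu/3$. If $q$ tends to a nonzero limit, then $Q^0_q(s)$ converges for each $s>0$, and $\int_0^\infty Q_q^0\,ds=\pi\nu v(q)\int_{L_q}1$ converges to the integral of the limit. Since $|F(Q)|\le Q$, the numbers $\Psi^0_q$ converge to their continuum counterparts. By \eqref{Psibd}, $E_\RPA/N$ tends to the continuum integral $e_\RPA(g)$.

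In $h^3E_x$, the region $D^0<\eta$ contributes at most $\eta^{2/5}J_{7/5}$. Outside this region we have $|a-i||a-j|\ge\eta/2$, so the integrand is bounded, and it is $O(|a|^{-6})$. Hence $E_x/N$ tends to the continuum exchange integral, which is $g^2$ times a constant. By Theorem~\ref{thm:energy}, $\lim E_c(t_*)/N$ differs from the sum of the two limits by at most $Cg^{13/6}$.

\emph{Expansion of the ring integral.} This is the classical computation of \cite{GB}, which we repeat with a remainder estimate. Write $q$ for $|q|$, put $s=2qw$, and let $\varphi(x)=\max(1-x^2,0)$. The set $L_q$ may be replaced by the whole Fermi ball, because the additional terms cancel as in Lemma~\ref{lem:count}(c). This gives $Q^0_q(s)=g\,\Pi(q,w)/q^2$, where
\[
\Pi(q,w)=\pi\nu\int_0^\infty\frac{\varphi(x-q/2)-\varphi(x+q/2)}{q}\,\frac{x\,dx}{x^2+w^2},
\]
and
\[
e_\RPA(g)=\frac3{\pi\nu}\int_0^\infty\!\!\int_0^\infty F\big(g\Pi(q,w)/q^2\big)\,q^3\,dq\,dw .
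\]
For $q\ge1$ we have $\Pi\le C/(q^2+w^2)$, so this range contributes a constant times $g^2$, plus $O(g^3)$.

For $q\le1$, the difference quotient equals $2x$ on $[0,1-q/2]$, is bounded by $2$, and vanishes for $x\ge1+q/2$. Hence
\[
|\Pi(q,w)-\Pi_0(w)|\le\frac{Cq}{1+w^2},\qquad\Pi_0(w)=2\pi\nu\int_0^1\frac{x^2\,dx}{x^2+w^2}.
\]
Replacing $\Pi$ by $\Pi_0$ changes the integral of the quadratic part $-x^2/2$ of $F$ by a finite constant times $g^2$. The remaining part has the derivative $x^2/(1+x)\le\min(x,x^2)$, and its integral changes by $O(g^{5/2})$. Finally, the substitution $x=\beta/q^2$ gives
\[
\int_0^1F(\beta/q^2)\,q^3\,dq=\frac{\beta^2}4\Big(\log\beta-\frac12\Big)+O(\beta^3),
\]
and
\[
\int_0^\infty\Pi_0^2\,dw=2\pi^3\nu^2\int_0^1\!\!\int_0^1\frac{xx'}{x+x'}\,dx\,dx'=\frac{4\pi^3\nu^2}{3}(1-\log2).
\]
Taking $\beta=g\Pi_0(w)$, we obtain
\[
e_\RPA(g)=\pi^2\nu(1-\log2)\,g^2\log g+\text{const}\cdot g^2+O(g^{5/2}).
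\]
Multiplication by the energy unit $1/(2\pi^4g^2)$ and \eqref{rs} complete the proof.
\end{proof}

\section{Conclusions}

We have shown that the CCD method is well posed for the Coulomb electron gas at high density, uniformly in the number of electrons and in the plane-wave basis. Its energy is extensive, has a thermodynamic limit, and follows the Gell-Mann--Brueckner law. In the mean-field regime it agrees with the exact ground-state energy to a higher order than the correlation energy. No gap is assumed, and no term of the equations is discarded.

The stability comes from a different source than in the monotonicity theory of \cite{RS,LK}. There it is inherited from a spectral gap of the Hamiltonian or of the Fock operator. Here it is produced by the nonlinear terms. The rings screen the interaction, the screened amplitudes open a gap through the mosaic terms, and the gap keeps the ladders and crossed rings small.

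Some questions are left open. The threshold $g_0$ is small, and we do not claim that it reaches the densities of real metals. We have treated closed shells in cubic boxes, and uniqueness holds among admissible amplitudes only. The extended method and higher excitation ranks contain further self-energy terms, which may cancel part of the gap. It would be of interest to know whether these methods remain solvable for metals in the thermodynamic limit.

\end{document}
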